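\documentclass[10pt,a4paper]{article}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}

\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\Qp}{\Q_p}
\newcommand{\Zp}{\Z_p}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Iw}{\mathrm{Iw}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Ev}{\mathrm{Ev}}
\newcommand{\res}{\mathrm{res}}
\newcommand{\h}{\mathrm{H}}
\newcommand{\hc}[1]{\mathrm{H}^{#1}_{\mathrm{c}}}
\newcommand{\hbm}[1]{\mathrm{H}_{#1}^{\mathrm{BM}}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\sC}{\mathscr{C}}
\newcommand{\sD}{\mathscr{D}}
\newcommand{\sE}{\mathscr{E}}
\newcommand{\sS}{\mathscr{S}}
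\newcommand{\sW}{\mathscr{W}}
\newcommand{\sX}{\mathscr{X}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\sw}{\mathsf{w}}
\newcommand{\oB}{\overline{B}}
\newcommand{\oU}{\overline{U}}
\newcommand{\oY}{\overline{Y}}

\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{question}{Question}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{example}{Example}

\title{On critical slope refinements and the classical locus\\ in the $\GL_N$ eigenvariety}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\pi$ be a cohomological cuspidal automorphic representation of $\GL_N(\A)$ of regular weight. We prove that every $p$-refinement of $\pi$, whatever its slope, is a point of the eigenvariety, and that the top degree cohomology of $\pi$ lifts to overconvergent cohomology over the whole of weight space. We assume no self-duality and nothing about Galois representations. We deduce the dimension formula for symplectic families conjectured by Barrera Salazar, Graham and Williams, for all refinements, when the weight is regular and the Galois representation is irreducible. We also give a counterexample to their conjecture on general classical families for $\GL_4$.
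\end{abstract}

\setcounter{tocdepth}{1}
{\footnotesize\tableofcontents}

\section{Introduction}

Let $G=\GL_N$ over $\Q$, and let $p$ be a prime. This paper compares two supplies of Hecke eigensystems for $G$:
\begin{itemize}
\item[(1)] The $p$-refinements $\tilde\pi=(\pi,\alpha)$, where $\pi$ is a regular algebraic cuspidal automorphic representation (RACAR) and $\alpha$ is an eigensystem in its Iwahori invariants; and
\item[(2)] The points of the eigenvariety, that is, the finite slope eigensystems in overconvergent cohomology.
\end{itemize}
The eigenvariety is built to interpolate (1), but for $N\geq4$ it was not, to our knowledge, known to contain (1). We prove that it does in regular weight (Theorem \ref{thm:A}). We then apply this to the conjectures of Barrera Salazar, Graham and Williams \cite{BGW} on classical families (Theorems \ref{thm:B} and \ref{thm:C}).

\subsection{Classical points}

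Let $\pi$ have weight $\lambda$, and let $K=K^p\Iw$ be a level that is Iwahori at $p$. Then $\pi$ contributes to the cohomology of the locally symmetric space $S_K$ in the degrees between
\[
b=\lfloor N^2/4\rfloor\qquad\text{and}\qquad t=\lfloor (N+1)^2/4\rfloor-1.
\]
For an affinoid $\Omega\ni\lambda$ in the weight space $\sW$, there is a specialisation map from overconvergent cohomology to the $\pi$-part of classical cohomology,
\[
r_\pi:\hc{t}(S_K,\sD_\Omega)\longrightarrow\hc{t}(S_K,V_\lambda^\vee)_\pi.
\]

\begin{question}\label{q}
Is every $p$-refinement of $\pi$ a point of weight $\lambda$ on the eigenvariety? More strongly, is $r_\pi$ surjective?
\end{question}

The existence of these points is predicted by Hansen's conjectures \cite[\S1.2]{Han17}. The surjectivity is a hypothesis in \cite[\S8.4]{BGW}, where it is suggested that it always holds.

\subsection{Previous work on classical points}

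The control theorem of Ash--Stevens, Urban and Hansen \cite{AS08,Urb11,Han17} answers Question \ref{q} for refinements of \emph{non-critical slope}, meaning $v_p(\alpha(U_{p,r}^\circ))<\lambda_r-\lambda_{r+1}+1$ for $1\leq r<N$. The point also exists when $\tilde\pi$ is already known to be a limit of such refinements, as happens for some functorial transfers. For $N\leq3$, the degree $t$ is the virtual cohomological dimension, so lifting to cohomology without supports is automatic. For $N\geq4$, the BGG resolution shows only that $\pi$ contributes in \emph{some} weight $w\cdot\lambda$, where $w$ is in the Weyl group. In Emerton's construction \cite{Eme06}, the analogous question is governed by an edge map. This is understood in small degrees \cite{Hil07}, or given vanishing results for completed cohomology that are not known for $\GL_N$ in general.

\begin{example}
Let $f$ be a non-CM newform of weight $k\geq3$ and level prime to $p$, let $N\geq4$, and let $\pi=\Sym^{N-1}f$ \cite{NT21}. If $v_p(a_p(f))\geq(k-1)/(N-1)$, then no refinement of $\pi$ has non-critical slope. There are in general $N!$ refinements, and the Coleman families through $f$ account for two of them.
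\end{example}

\subsection{Our results on classical points}

We say $\lambda$ is \emph{regular} if $\lambda_1>\dots>\lambda_N$.

\begin{thmx}\label{thm:A}
Let $\pi$ be a RACAR of $\GL_N(\A)$ of regular weight $\lambda$, and let $K=K^p\Iw$. Then $r_\pi$ is surjective for every affinoid $\Omega\subset\sW$ containing $\lambda$. In particular, if $\pi_f^K\neq0$, then every $p$-refinement of $\pi$ is a point of weight $\lambda$ on the eigenvariety of level $K$.
\end{thmx}

There is no condition on $N$, $p$, the tame level or the slope. The lifts we find have coefficients in bounded measures. One consequence is that any analytic family of Hecke eigenvalues interpolating $p$-refined RACARs of regular weight and fixed level maps to the eigenvariety (Proposition \ref{prop:interp}). Thus classical functorial transfers to $\GL_N$ can be interpolated even along families in which every point has critical slope.

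\subsection{Our results on classical families}\label{sec:intro families}

Let $N=2n$, and suppose $\pi$ is \emph{symplectic}, that is, it has a Shalika model for some character $\eta$. Suppose $\pi_p$ is unramified with distinct Satake parameters. These fall into $n$ pairs with product $\eta_p(p)$, and a refinement $\tilde\pi$ is an ordering $\theta_1,\dots,\theta_{2n}$ of them. Following \cite[\S3]{BGW}, let $X_P$ be the set of $r\in\{1,\dots,n\}$ such that the first $r$ parameters are paired with the last $r$. Let $P$ be the standard parabolic whose Levi $L_P$ has breaks after the positions $r$ and $2n-r$, for $r\in X_P$. Then $\tilde\pi$ is called \emph{optimally $P$-spin}. It has \emph{non-$P$-critical slope} if the slope bounds above hold at the breaks.

It is conjectured in \cite[\S4.4]{BGW} that every symplectic family through $\tilde\pi$ has dimension $\#X_P+1$. The upper bound is proved there. The lower bound is proved there when $\lambda$ is regular and $\tilde\pi$ has non-critical slope.

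\begin{thmx}\label{thm:B}
Let $\tilde\pi$ be as above, of regular weight, with $\pi_f^K\neq0$. Suppose that the $p$-adic Galois representation $\rho_\pi$ is irreducible, or that $\tilde\pi$ has non-$P$-critical slope. Then $\tilde\pi$ lies in the symplectic locus of the eigenvariety of level $K$, and every irreducible component of this locus through $\tilde\pi$ has dimension exactly $\#X_P+1$.
\end{thmx}

One expects $\rho_\pi$ always to be irreducible. This is known, for example, if $\pi$ is square-integrable at a finite place \cite{TY07}. For such $\pi$ the theorem applies to all $(2n)!$ refinements.

In \cite[\S4.5]{BGW} it is further expected that every \emph{classical} family through $\tilde\pi$ is symplectic. For $\GL_4$, it is conjectured there that every such family comes from $\mathrm{GSp}_4$ and has dimension $\#X_P+1$. These two statements are false.

\begin{thmx}\label{thm:C}
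There is an $11$-refined symplectic RACAR of $\GL_4(\A)$, of regular weight and with $\#X_P+1=2$, that lies on a $3$-dimensional classical cuspidal family.
\end{thmx}

We do not treat non-regular weights, where our method needs an unknown non-vanishing of central $L$-values (Remark \ref{rem:singular}). The conjecture of \cite[\S4.4]{BGW} also asserts that each symplectic family is the transfer of a family for $\mathrm{GSpin}_{2n+1}$. We prove the dimension formula, and do not construct that transfer.

\subsection{Rankin--Selberg cycles}

We prove Theorem \ref{thm:A} by exhibiting enough cycles that lift. They come from $H=\GL_{N-1}$, and there are three steps.
\begin{itemize}
\item[--] We choose a $p$-ordinary Eisenstein class on $H$. It lifts by Hida theory, and we push the lift to $G$ along the inclusion of flag varieties. This requires no division by $U_p$-eigenvalues of $\pi$, so the slope plays no role. The pairing of the cycle with $\pi^\vee$ is a product of $L$-values at points $s\geq1$, which are non-zero (\S\ref{sec:eis}).
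\item[--] The cycle is not compact. We show that a ramified twist at an auxiliary prime kills its boundary, even with coefficients in measures (\S\ref{sec:boundary}).
\item[--] We show that after a ramified twist at $p$, translates of the cycle detect every refinement (\S\ref{sec:local}).
\end{itemize}

These modular symbols go back to Kazhdan--Mazur--Schmidt \cite{KMS00} and, with an Eisenstein class on $H$, to Mahnkopf \cite{Mah05}. We rely on the archimedean non-vanishing theorem of Jin--Liu--Sun \cite{JLS25}. Loeffler--Rockwood--Zerbes \cite{LRZ} also push forward $p$-adic families of classes, but they use an open orbit and an ordinary projector on the larger group, whereas we use a closed orbit. For $N=2$, the second step is the classical fact that twisted sums of modular symbols are closed.

Given Theorem \ref{thm:A}, the proof of Theorem \ref{thm:B} combines two existing ideas: the construction of symplectic families from Friedberg--Jacquet evaluation maps \cite{BDW,BDGJW}, and the refinement-switching of \cite[\S6]{BGW}.

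\section*{Set-up and notation}

Let $N\geq2$. Write $B=TU$ and $\oB=T\oU$ for the upper and lower Borel subgroups of $G$, and $\Iw\subset G(\Zp)$ for the Iwahori subgroup attached to $B$. Embed $H=\GL_{N-1}$ by $h\mapsto\mathrm{diag}(h,1)$; a subscript $H$ on a subgroup denotes its intersection with $H$. Fix an isomorphism $\C\cong\overline\Q_p$, and write $E$ for this field. Rigid spaces are taken over a sufficiently large finite extension of $\Qp$, and we extend scalars to $E$ when comparing with automorphic forms.

Let $Y$ be the space of positive definite quadratic forms on $\R^N$ modulo scaling. Let $Y_H$ be the space of such forms on $\R^{N-1}$, \emph{not} modulo scaling, embedded in $Y$ by adding $x_N^2$. For levels $K$ and $J$ put
\[
S_K=G(\Q)^+\backslash\big(Y\times G(\A_f)/K\big),\qquad S_J^H=H(\Q)^+\backslash\big(Y_H\times H(\A_f)/J\big),
\]
where $+$ means positive determinant. Levels are products of local groups. We take them neat, treating other levels by passing to invariants. These spaces are oriented manifolds, of dimensions $b+t$ and $b+b'$, where $b'=\lfloor(N-1)^2/4\rfloor$. Modules for $K_p$ give local systems on $S_K$. We omit the level to denote the direct limit of cohomology over all levels.

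Let $V_\lambda$ be the algebraic representation of highest weight $\lambda$. A RACAR $\pi$ has \emph{weight $\lambda$} if it is cohomological with coefficients in $V_\lambda^\vee$. Then $\lambda_i+\lambda_{N+1-i}=\sw$ is independent of $i$, and $\pi=\pi^{\mathrm u}\otimes|\det|^{\sw/2}$ with $\pi^{\mathrm u}$ unitary and $\pi_\infty^{\mathrm u}$ tempered \cite[Lem.\ 4.9]{Clo90}. A subscript $\pi$ denotes the generalised eigenspace for the unramified Hecke operators. By \cite{Fra98,JS81}, this summand consists of cuspidal classes, and is the same with or without compact support. In degree $b$ and infinite level, each of its non-zero eigenspaces for $\pi_0(G(\R))$ is one copy of $\pi_f$.

Let $t_{p,r}=\mathrm{diag}(pI_r,I_{N-r})$ and $U_{p,r}^\circ=\lambda(t_{p,r})[\Iw\, t_{p,r}\Iw]$. Let $\cH$ be the polynomial algebra on the $U_{p,r}^\circ$ over the unramified Hecke algebra. The eigensystems in the Iwahori invariants of an unramified principal series correspond to the orderings $\theta_1,\dots,\theta_N$ of its Satake parameters, by
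\begin{equation}\label{eq:u}
\alpha(U_{p,r}^\circ)=u_1\cdots u_r,\qquad u_i=p^{\lambda_i+(N+1)/2-i}\,\theta_i.
\end{equation}

Finally, $w:\sE\to\sW$ is the eigenvariety of level $K=K^p\Iw$ \cite[Thm.\ 1.1.2]{Han17}. As in \cite[\S4.1]{BGW}, its points of weight $\lambda$ are the finite slope $\cH$-eigensystems in $\hc{\bullet}(S_K,\sD_\lambda)$. It is finite over $\sW\times\mathbf G_m$ via $(w,\prod_rU_{p,r}^\circ)$, and its structure sheaf is generated over this base by $\cH$.

\part{Classical points of arbitrary slope}

\section{Negligible classes}\label{sec:negligible}

\subsection{Homology with coefficients in measures}

Let $o$ be the base point of $G(\Qp)/\oU(\Qp)$. For any level $K$, let
\[
\cM_K=\Zp[\![K_po]\!]\otimes_{\Zp}E
\]
be the $K_p$-module of bounded measures on the orbit $K_po$. Fix a dominant weight $\lambda$ and a non-zero $\oU$-invariant vector $v\in V_\lambda^\vee$; it has weight $-\lambda$. There is a $K_p$-equivariant map
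\[
r_\lambda:\cM_K\longrightarrow V_\lambda^\vee,\qquad m\longmapsto\int xv\,dm(x).
\]
Put $\mu=(\lambda_1,\dots,\lambda_{N-1})$. The $H$-span of $v$ is a copy of $V_\mu^\vee$. In the same way we get a map $r_\mu:\cM_J^H\to V_\mu^\vee$ on the measures on $J_po$. If $J\subset K$, then $\cM_J^H\subset\cM_K$, and $r_\mu$ is the restriction of $r_\lambda$.

\begin{definition}
\begin{itemize}
\item[--] A class in $\h^b(S_K,V_\lambda)$ is \emph{negligible} if it pairs to zero with the image of $\h_b(S_K,\cM_K)$ under $r_\lambda$.
\item[--] A class in $\hc{b}(S_J^H,V_\mu)$ is \emph{negligible} if it pairs to zero with the image of the Borel--Moore homology $\hbm{b}(S_J^H,\cM_J^H)$ under $r_\mu$.
\end{itemize}
\end{definition}

\begin{lemma}\label{lem:formal}
\begin{enumerate}[(i)]
\item A class is negligible if and only if its pullback to a smaller level is negligible. So the notion makes sense in $\h^b(S,V_\lambda)$ and in $\hc{b}(S^H,V_\mu)$.
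\item The negligible subspace of $\h^b(S,V_\lambda)$ is stable under $\oB(\Qp)\times G(\A_f^p)\times\pi_0(G(\R))$. The same holds for $H$.
\end{enumerate}
\end{lemma}

\begin{proof}
We treat $G$; the proof for $H$ is identical.

(i) Let $K'\subset K$. The module $\Ind_{K'}^K\cM_{K'}$ consists of the measures on $K/(K'^p\times(K'_p\cap\oU))$. This is a finite cover of $K_po$. Pushforward of measures to $K_po$ has a $K$-equivariant section, which spreads mass evenly over the fibres. By Shapiro's lemma, $\h_b(S_{K'},\cM_{K'})\to\h_b(S_K,\cM_K)$ is therefore surjective. This map is compatible with $r_\lambda$, and pushforward in homology is adjoint to pullback in cohomology.

(ii) Only the action at $p$ needs comment. Let $g=a\bar u$ with $a\in T(\Qp)$ and $\bar u\in\oU(\Qp)$. Translation by $g$ identifies $S_{gKg^{-1}}$ with $S_K$, and acts on the coefficients $V_\lambda^\vee$ by $g^{-1}$. The bijection $x\mapsto g^{-1}xa$ from $gK_pg^{-1}o$ to $K_po$ identifies $\cM_{gKg^{-1}}$ with $\cM_K$. Under $r_\lambda$ it induces $\lambda(a)^{-1}g^{-1}$. So translation by $g$ matches the two images of $r_\lambda$ in homology.
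\end{proof}

\subsection{The main result}

For the rest of Part I, let $\pi$ be a RACAR of regular weight $\lambda$, and put $\Pi=\pi^\vee$. Fix a sign occurring in $\hc{b}(S,V_\lambda)_\Pi\cong\h^b(S,V_\lambda)_\Pi$, and identify the corresponding eigenspace with $\Pi_f$. We assume nothing about $\pi_p$.

\begin{theorem}\label{thm:negligible}
Every negligible vector of $\Pi_f$ has zero image in the Jacquet module $(\Pi_f)_{\oU(\Qp)}$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:A}, given Theorem \ref{thm:negligible}]
Let $K=K^p\Iw$. In an admissible representation, the Iwahori invariants map isomorphically onto the $T(\Zp)$-invariants of the Jacquet module, for either $U$ or $\oU$ (see \cite[\S2]{Cas80}). The negligible subspace is the sum of its sign eigenspaces, by Lemma \ref{lem:formal}(ii). So $\h^b(S_K,V_\lambda)_\Pi$ contains no non-zero negligible class.

Poincar\'e duality identifies $\h_b(S_K,-)$ with $\hc{t}(S_K,-)$, and makes $\hc{t}(S_K,V_\lambda^\vee)_\pi$ the dual of $\h^b(S_K,V_\lambda)_\Pi$. Hence
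\[
\hc{t}(S_K,\cM_K)\longrightarrow\hc{t}(S_K,V_\lambda^\vee)_\pi
\]
is surjective. Now $\sD_\Omega$ is dual to a space of continuous functions $f$ on $\Iw$ that are left invariant under $\Iw\cap\oU$. Sending a measure $m$ to the distribution $f\mapsto\int f(x^{-1})\,dm(x)$ factors $r_\lambda$ as
\[
\cM_K\longrightarrow\sD_\Omega\longrightarrow\sD_\lambda\longrightarrow V_\lambda^\vee.
\]
So $r_\pi$ is surjective. It is $\cH$-equivariant, and the $U_{p,r}^\circ$ are invertible on its target. For $h\gg0$, the finite-dimensional space $\hc{t}(S_K,\sD_\lambda)^{\leq h}$ thus surjects onto the target, and contains every eigensystem that occurs there.
\end{proof}

\section{The boundary of Rankin--Selberg cycles}\label{sec:boundary}

For $J\subset K$, the map $S_J^H\to S_K$ is proper (see \S\ref{sec:compactify}). Let $\chi$ be a finite order Hecke character, and view $\chi\circ\det$ as a locally constant function on $S^H$. Define
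\[
\res_\chi:\hc{b}(S,V_\lambda)\longrightarrow\hc{b}(S^H,V_\mu)
\]
by pulling back, applying the map $V_\lambda\to V_\mu$ dual to $V_\mu^\vee\subset V_\lambda^\vee$, and multiplying by $\chi\circ\det$. Let $\ell\neq p$ be a prime, and let $e_\ell$ denote averaging over $H(\Z_\ell)$. In this section we prove:

\begin{proposition}\label{prop:boundary}
Suppose $\chi_\ell|_{\Z_\ell^\times}$ has order at least $N$. Let $c\in\hc{b}(S,V_\lambda)$ be fixed by some maximal compact subgroup of $G(\Q_\ell)$. If the image of $c$ in $\h^b(S,V_\lambda)$ is negligible, then $e_\ell\res_\chi(c)$ is negligible.
\end{proposition}

Choose $K$ fixing $c$, with $K_\ell$ maximal compact. Choose $J\subset K$ such that $\chi\circ\det$ is trivial on $J$, and $J_\ell$ is normal in $H(\Z_\ell)$. Put $M=\cM_K$ and
\[
I=E[G(\A_f)]\otimes_{E[K]}M,\qquad I^H=E[H(\A_f)]\otimes_{E[J]}M.
\]
Then $\h_\bullet(S_K,M)$ is the $G(\Q)^+$-equivariant homology of $Y$ with coefficients in $I$, and similarly for $H$. Define an $H(\Q)^+$-equivariant map
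\[
\kappa:I^H\longrightarrow I,\qquad h\otimes m\longmapsto\frac1{[H(\Z_\ell):J_\ell]}\sum_{j\in H(\Z_\ell)/J_\ell}\chi(\det hj)\,hj\otimes m.
\]
With coefficients $V_\mu^\vee\subset V_\lambda^\vee$, the same formula induces the transpose of $e_\ell\res_\chi$.

\subsection{Compactifications}\label{sec:compactify}

Let $\oY$ be the Borel--Serre bordification \cite{BS73}. Its boundary is the union of faces $e(Q)$, indexed by the set $\cT$ of proper rational parabolics of $G$. Let $\epsilon=\mathrm{diag}(1,\dots,1,-1)$, so that $Y_H=Y^\epsilon$.

If $\epsilon$ fixes a point of $e(Q)$, then it normalises $Q$, so $\epsilon\in Q$. The corner attached to $Q$ is then $e(Q)\times[0,\infty)^r$, with $\epsilon$ acting trivially on the second factor. Hence $\oY^\epsilon$ is a manifold with corners with interior $Y_H$. Its boundary meets only the faces indexed by $\cT^\epsilon=\{Q\in\cT:\epsilon\in Q\}$.

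The group $G(\Z)$ acts properly and cocompactly on $\oY$, so only finitely many conjugates of $\epsilon$ have a fixed point in a compact fundamental set. It follows that the centraliser $H(\Z)\times\{\pm1\}$ of $\epsilon$ acts cocompactly on $\oY^\epsilon$. Thus $\oY^\epsilon\subset\oY$ gives compactifications of $S_J^H$ and $S_K$ as manifolds with corners, together with a map between them taking boundary to boundary. Borel--Moore homology is homology relative to the boundary. We get a commutative diagram with exact bottom row
\begin{equation}\label{eq:diagram}
\begin{array}{ccccc}
&&\hbm{b}(S_J^H,M)&\longrightarrow&\h_{b-1}(\partial S_J^H,M)\\[2pt]
&&\big\downarrow{\scriptstyle\kappa_*}&&\big\downarrow{\scriptstyle\kappa_\partial}\\[2pt]
\h_b(S_K,M)&\longrightarrow&\hbm{b}(S_K,M)&\longrightarrow&\h_{b-1}(\partial S_K,M).
\end{array}
\end{equation}
We will show that $\kappa_\partial=0$.

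\subsection{Unipotent coinvariants at $\ell$}

For $Q\in\cT$ with unipotent radical $U_Q$, let $I_Q$ be the module of coinvariants of $I$ under $U_Q(\Q_\ell)\subset G(\A_f)$.

\begin{lemma}\label{lem:unipotent}
The map $\h_\bullet(U_Q(\Q),I)\to\h_\bullet(U_Q(\Q),I_Q)$ is an isomorphism.
\end{lemma}

\begin{proof}
As $K_\ell$ acts trivially on $M$, the modules $I$ and $I_Q$ are sums of copies of $M$, indexed by $G(\A_f)/K$ and $U_Q(\Q_\ell)\backslash G(\A_f)/K$ respectively. By strong approximation, the $U_Q(\Q)$-orbits on both sets are indexed by $U_Q(\A_f)\backslash G(\A_f)/K$. By Shapiro's lemma, on the orbit of $g$ our map is $\h_\bullet(\Gamma,M)\to\h_\bullet(\Gamma',M)$. Here $\Gamma=U_Q(\Q)\cap gKg^{-1}$, and $\Gamma'$ is defined in the same way with no condition at $\ell$.

Since $U_Q(\Q_\ell)$ is an increasing union of open pro-$\ell$ groups, $\Gamma'$ is an increasing union of groups $\Gamma_j$ containing $\Gamma$ with $\ell$-power index. It suffices to treat $\Gamma\subset\Gamma_j$. An inclusion of nilpotent groups of finite index prime to $p$ is an isomorphism on homology with coefficients in $\mathbf F_p$ \cite[Ch.\ I]{HMR75}. The group $\Gamma_j$ acts on $\Zp[\![K_po]\!]$ through the pro-$p$ group $U_Q(\Qp)\cap g_pK_pg_p^{-1}$. So this module is an inverse limit of finite modules, each an iterated extension of trivial modules $\mathbf F_p$. Both $\Gamma$ and $\Gamma_j$ have finite classifying spaces, so their homology commutes with this limit. We conclude by tensoring with $E$.
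\end{proof}

\begin{lemma}\label{lem:kill}
If $Q\in\cT^\epsilon$, then the composite $I^H\xrightarrow{\ \kappa\ }I\to I_Q$ is zero.
\end{lemma}

\begin{proof}
Enlarging $Q$ shrinks $U_Q$, so we may assume $Q$ is maximal. Consider the image of $h\otimes m$. The parabolic $Q'=h_\ell^{-1}Qh_\ell$ over $\Q_\ell$ contains $\epsilon$, and we must show that
\begin{equation}\label{eq:sum}
\sum_{j\in H(\Z_\ell)/J_\ell}\chi_\ell(\det j)\,[U_{Q'}\,j\,K_\ell]=0\qquad\text{in }E[U_{Q'}\backslash G(\Q_\ell)/K_\ell].
\end{equation}
Let $W\subset\Q_\ell^N$ be the proper non-zero subspace stabilised by $Q'$, and put $W'=W\cap\Q_\ell^{N-1}$. As $W$ is $\epsilon$-stable, either $W=W'$ or $W=W'\oplus\Q_\ell e_N$. Write $\Z_\ell^{N-1}=A_1\oplus A_2$, where $A_1$ spans $W'$. For $a\in\Z_\ell^\times$, let $z(a)\in H(\Z_\ell)$ act on $A_1\oplus A_2$ by $(a,1)$ in the first case, and by $(1,a)$ in the second. Then $z(a)$ acts on each of $W$ and $\Q_\ell^N/W$ by a unit scalar, and $\det z(a)=a^k$ with $1\leq k\leq N-1$.

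Identify $G(\Q_\ell)/K_\ell$ with the set of lattices in $\Q_\ell^N$. The $U_{Q'}$-orbit of a lattice is determined by the lattices it induces in $W$ and $\Q_\ell^N/W$, so $z(a)$ fixes every orbit. Substituting $z(a)j$ for $j$ shows that the sum in \eqref{eq:sum} is unchanged on multiplication by $\chi_\ell(a)^k$. By our assumption on $\chi_\ell$, we can choose $a$ with $\chi_\ell(a)^k\neq1$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:boundary}}

We first pass to the Tits building. Give $\cT$ the topology in which the smallest neighbourhood of $Q$ is $\{Q':Q'\supset Q\}$. The map $\partial\oY\to\cT$ sending $e(Q)$ to $Q$ is continuous and equivariant. The preimage of this neighbourhood is $e(Q)\times\partial([0,\infty)^r)$, which is contractible. By \cite[Thms.\ 2 and 6]{McC66}, the map is a weak equivalence, and any poset with this topology is naturally weakly equivalent to its order complex. Moreover $\partial\oY^\epsilon$ maps into $\cT^\epsilon$. Write $C_\bullet$ for the simplicial chains of the order complex. Then $\kappa_\partial$ factors through the map
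\begin{equation}\label{eq:building}
\h_\bullet\big(H(\Q)^+,C_\bullet(\cT^\epsilon)\otimes I^H\big)\longrightarrow\h_\bullet\big(G(\Q)^+,C_\bullet(\cT)\otimes I\big)\cong\h_\bullet(\partial S_K,M).
\end{equation}

Define a $G(\Q)^+$-equivariant quotient $D_\bullet$ of $C_\bullet(\cT)\otimes I$ by
\[
D_k=\bigoplus_{Q_0\subsetneq\dots\subsetneq Q_k}I_{Q_k}.
\]
The differential descends to $D_\bullet$ because $U_{Q_k}\subset U_{Q_{k-1}}$. The stabiliser of a chain is $Q_0(\Q)^+$, which contains $U_{Q_k}(\Q)$ as a normal subgroup. By Lemma \ref{lem:unipotent}, the Hochschild--Serre spectral sequence and Shapiro's lemma, $C_k(\cT)\otimes I\to D_k$ is an isomorphism on $G(\Q)^+$-homology for each $k$. So we may replace $C_\bullet(\cT)\otimes I$ by $D_\bullet$ in \eqref{eq:building}. But $C_\bullet(\cT^\epsilon)\otimes I^H\to D_\bullet$ is the zero map, by Lemma \ref{lem:kill}. Hence $\kappa_\partial=0$.

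Now let $z\in\hbm{b}(S_J^H,\cM_J^H)$. By \eqref{eq:diagram}, $\kappa_*z$ is the image of some $\tilde z\in\h_b(S_K,\cM_K)$. Thus
\[
\langle e_\ell\res_\chi(c),r_\mu(z)\rangle=\langle c,r_\lambda(\kappa_*z)\rangle=\langle c,r_\lambda(\tilde z)\rangle=0,
\]
since $c$ is negligible in $\h^b(S_K,V_\lambda)$. \qed

\section{Ordinary Eisenstein classes for $\GL_{N-1}$}\label{sec:eis}

\subsection{The Eisenstein series}

For $1\leq i\leq N-1$ put $a_i=\lambda_i+N/2-i$. Then $a_1>\dots>a_{N-1}$ is the infinitesimal character of $V_\mu$. Let $F$ be an imaginary quadratic field in which $p$ splits.
\begin{itemize}
\item[--] For $1\leq i<N/2$, choose a Hecke character of $F$, unramified at $p$, with archimedean component $z\mapsto z^{a_i}\bar z^{a_{N-i}}$. Let $\tau_i$ be its automorphic induction to $\GL_2(\A)$. It is cuspidal, and $\tau_{i,\infty}$ is an essentially discrete series with infinitesimal character $(a_i,a_{N-i})$.
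\item[--] If $N$ is even, let $\tau_{N/2}=\xi|\cdot|^{a_{N/2}}$, where $\xi$ is a Dirichlet character unramified at $p$. Its parity is chosen below.
\end{itemize}
Write $\tau_i=\tau_i^{\mathrm u}\otimes|\det|^{s_i}$, with $\tau_i^{\mathrm u}$ unitary. Each $\tau_i^{\mathrm u}$ is everywhere tempered, and
\begin{equation}\label{eq:si}
s_i=\tfrac12(\lambda_i+\lambda_{N-i})=\tfrac12\sw+\tfrac12(\lambda_i-\lambda_{i+1}).
\end{equation}
The differences $a_i-a_{N-i}$ are distinct, so no two of the $\tau_i$ are twists of each other.

Let $\Sigma$ be the normalised parabolic induction of $\bigotimes_i\tau_i$ to $H(\A)$, with the blocks arranged in non-increasing order of $s_i$. As the $\tau_i^{\mathrm u}$ are distinct, the associated Eisenstein series are holomorphic at this point \cite{MW89}. They give a map from $\Sigma$ to the automorphic forms on $H$.

The representation $\Sigma_\infty$ is irreducible and generic, and has cohomology with coefficients in $V_\mu^\vee$, starting in degree $b'$ (see \cite{JLS25}). In that degree both signs occur if $N$ is odd. If $N$ is even, one sign occurs, and it changes with the parity of $\xi$. We use the following case of \cite[Thm.\ 1.6(b)]{JLS25}, which does not require temperedness.

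\begin{theorem}[Jin--Liu--Sun]\label{thm:JLS}
Take irreducible generic representations of $G(\R)$ and $H(\R)$, cohomological with coefficients in $V$ and $V'$, where $\mathrm{Hom}_H(V\otimes V',\C)\neq0$. The Rankin--Selberg integral at $s=1/2$, divided by its $L$-factor, pairs their cohomology groups of degrees $b$ and $b'$. This pairing is non-zero on any two sign eigenvectors whose signs multiply to the orientation character of $Y_H$.
\end{theorem}

We may therefore choose $\xi$, and a class of degree $b'$ for $\Sigma_\infty$, so that the pairing with our fixed class for $\Pi_\infty$ is non-zero. The Eisenstein series and this class give $H(\A_f)$-equivariant maps
\[
\mathrm{Eis}:\Sigma_f\longrightarrow\h^{b'}(S^H,V_\mu^\vee),\qquad q:\hc{b}(S^H,V_\mu)\longrightarrow\Sigma_f^\vee,
\]
where $q$ is the transpose of $\mathrm{Eis}$ under Poincar\'e duality.

\subsection{Non-vanishing}

\begin{proposition}\label{prop:RS}
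For any finite order Hecke character $\chi$ with $\chi_\infty=1$, the map $q\circ\res_\chi:\Pi_f\to\Sigma_f^\vee$ is surjective.
\end{proposition}

\begin{proof}
The image is a subrepresentation of an admissible representation. So it suffices, given a non-zero $\phi\in\Sigma_f$, to find $\varphi\in\Pi_f$ with $\langle\res_\chi(\varphi),\mathrm{Eis}(\phi)\rangle\neq0$.

Let $R$ be a finite set of primes outside which $\Pi$, $\Sigma$, $\chi$ and $\phi$ are unramified, and take $\varphi$ spherical outside $R$. Cusp forms decrease rapidly, and Eisenstein series have moderate growth. So, as in \cite{Mah05}, the pairing is the value at $s=1/2$ of a finite sum of entire Rankin--Selberg integrals over $H(\Q)\backslash H(\A)$. These unfold to integrals of Whittaker functions. By the unramified computation, and the formula for the Whittaker coefficient of an Eisenstein series \cite{Sha81}, the pairing is a non-zero multiple of
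\[
\wp\cdot L(\tfrac12,\Pi_\infty\times\Sigma_\infty)\cdot Z_R\cdot\frac{\prod_iL^R(\tfrac12,\Pi\times\tau_i\chi)}{\prod L^R(1+s_i-s_j,\tau_i^{\mathrm u}\times\tau_j^{\mathrm u,\vee})}.
\]
Here $\wp\neq0$ is the pairing of Theorem \ref{thm:JLS}. The lower product is over the pairs of blocks in which $i$ precedes $j$, so that $s_i\geq s_j$. Finally
\[
Z_R=\int_{U_H(\Q_R)\backslash H(\Q_R)}W_{\varphi_R}(h)\,W_{\phi_R}(h)\,\chi(\det h)\,dh.
\]

By \eqref{eq:si},
\begin{equation}\label{eq:Lvalue}
L^R(\tfrac12,\Pi\times\tau_i\chi)=L^R\Big(\tfrac{1+\lambda_i-\lambda_{i+1}}2,\ \pi^{\mathrm u,\vee}\times\tau_i^{\mathrm u}\chi\Big).
\end{equation}
As $\lambda$ is regular, every partial $L$-value above is taken at a real point $\geq1$, for two unitary cuspidal representations that are not dual to each other. Each is therefore finite and non-zero \cite{JS81,Sha81}. The archimedean $L$-factor is finite and non-zero because $\pi_\infty^{\mathrm u}$ and the $\tau_{i,\infty}^{\mathrm u}$ are tempered.

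At each finite place, $\Sigma$ is induced from essentially tempered representations in non-increasing order of exponents. The map to its Whittaker model is thus injective \cite{JS83}, and $W_{\phi_R}\neq0$. By the theorem of Gelfand--Kazhdan on the Kirillov model \cite[\S5]{BZ76}, the restriction of $W_{\varphi_R}$ to $H(\Q_R)$ can be any smooth Whittaker function with compact support modulo $U_H(\Q_R)$. So we can arrange that $Z_R\neq0$.
\end{proof}

\subsection{Lifting to measures}

Let $\m$ be the maximal ideal of the unramified Hecke algebra of $H$ attached to $\Sigma$.

\begin{lemma}\label{lem:degree}
For every $J$, we have $\h^i(S_J^H,V_\mu^\vee)_\m=0$ unless $i=b'$.
\end{lemma}

\begin{proof}
The space $S_J^H$ is the product of $\R_{>0}$ with the usual locally symmetric space of $H$. By \cite[Thms.\ 14 and 18]{Fra98}, its cohomology is computed by automorphic forms, and these have a finite filtration whose graded pieces are sums of direct summands of modules $\Ind_Q^H(\tau\otimes\Sym\,\mathfrak a^*)$. Here $\tau$ is an essentially discrete automorphic representation of the Levi of $Q$, and $\mathfrak a$ is the Lie algebra of the centre of this Levi modulo the centre of $H$.

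If $\m$ occurs in such a module, then $\tau$ has cuspidal support $\{\tau_i\}$ \cite{JS81}. No two of the $\tau_i$ are twists of each other, so by \cite{MW89}, $\tau$ is $\bigotimes_i\tau_i$ in some order. The $\mathfrak a$-cohomology of $\Sym\,\mathfrak a^*$ lies in degree $0$, and each discrete series of $\GL_2(\R)$ has cohomology only in degree $1$. So, as in \cite[Thm.\ III.3.3]{BoW00}, the module has cohomology only in degree $l+\lfloor(N-1)/2\rfloor$. Here $l$ is the length of the Kostant representative determined by the infinitesimal characters of the blocks.

The intervals $[a_{N-i},a_i]$ are strictly nested. So for any two blocks, exactly half of the pairs consisting of an entry from each are in increasing order. Hence $l=\frac12\dim U_Q$, whatever the order of the blocks. If $N-1=2r$, the degree is $(r^2-r)+r$. If $N-1=2r+1$, it is $r^2+r$. In both cases it equals $b'$.
\end{proof}

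The valuations of the Satake parameters of $\tau_{i,p}$ are determined by the infinity type. As $p$ splits in $F$, they are $-a_i$ and $-a_{N-i}$ (or just $-a_i$, if $i=N/2$). So we can order the Satake parameters of $\Sigma_p$ with $v_p(\theta_i)=-a_i$ for all $i$. Let $\phi_p\in\Sigma_p^{\Iw_H}$ be an eigenvector for this ordering. By \eqref{eq:u} for $H$, it is \emph{ordinary}: its $U_{p,r}^\circ$-eigenvalues are $p$-adic units.

\begin{lemma}\label{lem:hida}
Let $J=J^p\Iw_H$, and let $\phi^p\in\Sigma_f^p$ be fixed by $J^p$. Then $\mathrm{Eis}(\phi_p\otimes\phi^p)$ is in the image of $\h^{b'}(S_J^H,\cM_J^H)=\hbm{b}(S_J^H,\cM_J^H)$.
\end{lemma}

\begin{proof}
The Iwasawa algebra $\Lambda=\Zp[\![T_H(\Zp)]\!]$ acts on $\Zp[\![\Iw_Ho]\!]$ by right translation, and the $t_{p,r}$ act by conjugation. Let $A^j$ be the ordinary part of $\h^j(S_J^H,\Zp[\![\Iw_Ho]\!])$, and let $\Lambda\to E$ be given by the weight of $v$. Hida's control theorem (\cite{Hid95}; for the derived form see \cite[\S2]{LRZ}) says that the $A^j$ are finite over $\Lambda$, and that there is a Hecke-equivariant spectral sequence
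\[
\mathrm{Tor}^\Lambda_{-i}(A^j,E)\Longrightarrow\h^{i+j}(S_J^H,V_\mu^\vee)^{\mathrm{ord}}
\]
with edge map $r_\mu$. Localise it at $\m$. We may assume our class is non-zero. By Nakayama's lemma, the $j$th row vanishes if $(A^j\otimes_\Lambda E)_\m=0$. Let $j$ be maximal such that this space is non-zero. Then it maps isomorphically onto $\h^j(S_J^H,V_\mu^\vee)_\m^{\mathrm{ord}}$, and $j=b'$ by Lemma \ref{lem:degree}.
\end{proof}

\begin{proposition}\label{prop:delta}
There is a non-zero functional $\delta$ on $\Sigma_p^\vee$, transforming under $\oB_H(\Qp)$ by an unramified character, with the following property. For every $\phi^p\in\Sigma_f^p$, the functional $(\delta\otimes\phi^p)\circ q$ vanishes on the negligible classes in $\hc{b}(S^H,V_\mu)$.
\end{proposition}

\begin{proof}
The Iwahori invariants of $\Sigma_p^\vee$ map isomorphically onto its coinvariants under $T_H(\Zp)\oU_H(\Qp)$. Let $\delta$ be the functional on these coinvariants that agrees with $\phi_p$ on the Iwahori invariants. The transpose of $[\Iw_H\,t_{p,r}\Iw_H]$ is $[\Iw_H\,t_{p,r}^{-1}\Iw_H]$. This is a sum of operators $\bar ut_{p,r}^{-1}$ with $\bar u\in\oU_H(\Qp)$, so it acts on the coinvariants as a positive multiple of $t_{p,r}^{-1}$. As $\phi_p$ is an eigenvector, $\delta$ transforms by an unramified character.

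Let $c$ be negligible, and let $J^p$ fix $\phi^p$. For $k\gg0$, the class $(t_{p,1}\cdots t_{p,N-1})^{-k}c$ is fixed by $U_H(\Zp)$. Let $c'$ be its average over $J^p\times(\Iw_H\cap\oB_H)$. By the Iwahori factorisation, $c'$ is fixed by $J^p\Iw_H$. It is negligible by Lemma \ref{lem:formal}, and our functional takes values at $c$ and $c'$ that differ by a non-zero factor. Its value at $c'$ is $\langle c',\mathrm{Eis}(\phi_p\otimes\phi^p)\rangle$, which is zero by Lemma \ref{lem:hida}.
\end{proof}

\section{Proof of Theorem \ref{thm:negligible}}\label{sec:local}

\subsection{A local lemma}

In this subsection all groups are groups of $\Qp$-points. Let $T_j\cong\Qp^\times$ be the $j$th coordinate subgroup of $T$.

\begin{lemma}\label{lem:local}
Let $\Pi_p$ be an irreducible smooth representation of $G$. Choose $a\geq1$ such that every character of $T$ occurring in $(\Pi_p)_{\oU}$ is trivial on $(1+p^a\Zp)^N$. Let $\zeta$ be a non-zero functional on $\Pi_p$, transforming under $\oB_H$ by a character $\beta$. Suppose that $\beta|_{T_j}$ is non-trivial on $1+p^a\Zp$ for all $j\leq N-1$. Then any $\oB$-stable subspace $\cN\subset\ker\zeta$ has zero image in $(\Pi_p)_{\oU}$.
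\end{lemma}

\begin{proof}
Suppose not, and choose a $T$-eigenvector in the image of $\cN$. For a character $\vartheta$ of $T$, the functions in $\Ind_B^G\vartheta$ supported on the open cell $B\oU$ form a $\oB$-submodule $C_{\mathrm c}^\infty(\oU)$, whose Jacquet module is a line. By Bernstein's second adjointness theorem (see \cite{BK15}), there are a character $\vartheta$ and a surjection
\[
f:\Ind_B^G\vartheta\longrightarrow\Pi_p
\]
taking this line onto the line of our eigenvector. Note that $\vartheta$ is trivial on $(1+p^a\Zp)^N$.

\medskip
\textbf{Step 1: $\zeta\circ f$ vanishes on the open cell.} Let $C_0\subset\oU$ be a compact open subgroup. Choose $x\in\cN$ with the same image in the Jacquet module as $f(1_{C_0})$. Then $x-f(1_{C_0})$ is killed by averaging over some compact open subgroup $C\supset C_0$ of $\oU$. Hence $f(1_C)\in\cN$. The $\oB$-translates of $1_C$ span $C_{\mathrm c}^\infty(\oU)$, since $T$ contracts $C$. So $f(C_{\mathrm c}^\infty(\oU))\subset\cN\subset\ker\zeta$.

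\medskip
\textbf{Step 2: The other orbits.} We claim that each $\oB_H$-orbit in $B\backslash G$ outside the open cell contains a point $Bw\bar u$, with $w$ a permutation matrix, such that $\bar u$ commutes with $T_j$ for some $j\leq N-1$.

Take any point $Bw\bar u$ of the orbit, with $w\neq1$ and $\bar u\in\oU$. Let $(x_1,\dots,x_N)$ be the last row of $\bar u^{-1}$, so $x_N=1$. As $w\neq1$, the group $w^{-1}Bw$ contains the root subgroup in position $(i+1,i)$ for some $i$. Multiplying $\bar u$ on the left by this subgroup does not change the point, and adds an arbitrary multiple of $x_{i+1}$ to $x_i$. So we may assume that $x_i=0$ or $x_{i+1}=0$. In either case, $x_j=0$ for some $j\leq N-1$. Multiplying $\bar u$ on the right by $\oU_H$ does not change the $x_k$, and lets us assume that $\bar u$ differs from the identity only in its last row. Then $\bar u$ commutes with $T_j$, proving the claim.

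\medskip
\textbf{Step 3: Conclusion.} The subgroup $1+p^a\Zp\subset T_j$ fixes the point $Bw\bar u$, and acts trivially on the fibre there of the sheaf defining $\Ind_B^G\vartheta$. Modulus characters are trivial on this compact group, but $\beta$ is not. By Frobenius reciprocity, the orbit carries no non-zero $\beta$-equivariant distribution. By \cite[Thms.\ 6.9 and 6.15]{BZ76}, the same is then true of the whole complement of the open cell. With Step 1, this gives $\zeta\circ f=0$. This is a contradiction, as $f$ is surjective and $\zeta\neq0$.
\end{proof}

\subsection{End of the proof}

Choose a prime $\ell\neq p$ at which $\Pi$ and $\Sigma$ are unramified. Choose a finite order Hecke character $\chi$ such that:
\begin{itemize}
\item[--] $\chi_\infty=1$;
\item[--] $\chi_\ell|_{\Z_\ell^\times}$ has order at least $N$;
\item[--] $\chi_p$ is non-trivial on $1+p^a\Zp$, for $a$ as in Lemma \ref{lem:local}.
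\end{itemize}
For example, take the square of a character of conductor $(p\ell)^k$, with $k\gg0$.

By Lemma \ref{lem:formal}(ii) and the irreducibility of $\Pi_f^p$, the negligible subspace of $\Pi_f$ has the form $\cN\otimes\Pi_f^p$, where $\cN\subset\Pi_p$ is $\oB(\Qp)$-stable. As $\Pi_\ell$ is spanned by the translates of its spherical vector, this subspace is spanned by classes to which Proposition \ref{prop:boundary} applies. So $e_\ell\res_\chi$ maps it to negligible classes.

Fix a non-zero $\phi^p\in\Sigma_f^p$ that is invariant under $H(\Z_\ell)$. For $\varphi^p\in\Pi_f^p$, define a functional on $\Pi_p$ by
\[
\zeta(\varphi_p)=(\delta\otimes\phi^p)\big(q(\res_\chi(\varphi_p\otimes\varphi^p))\big).
\]
By Proposition \ref{prop:RS}, we can choose $\varphi^p$ so that $\zeta\neq0$. By the invariance of $\phi^p$, replacing $\res_\chi$ with $e_\ell\res_\chi$ does not change $\zeta$. So $\zeta(\cN)=0$, by Proposition \ref{prop:delta}. Finally, $\zeta$ transforms under $\oB_H(\Qp)$ by an unramified character times $\chi_p^{-1}\circ\det$. Lemma \ref{lem:local} now shows that $\cN$ has zero image in the Jacquet module. This proves Theorem \ref{thm:negligible}, and hence Theorem \ref{thm:A}. \qed

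\begin{remark}\label{rem:singular}
Regularity of $\lambda$ was used only to show that the values \eqref{eq:Lvalue} are non-zero. If $\lambda_i=\lambda_{i+1}$, then \eqref{eq:Lvalue} is a central value. Theorem \ref{thm:A} thus holds in any weight for which $\Sigma$ and $\chi$ can be chosen as above with these central values non-zero. We do not know that this is always possible.
\end{remark}

\part{Dimensions of classical families}

\section{Interpolating classical points}

The following is a form of Chenevier's interpolation theorem \cite{Che05}. The new content is in its last sentence, which has no condition on slopes.

\begin{proposition}\label{prop:interp}
Let $\sX\to\sW$ be a map from a reduced affinoid, and let $\psi:\cH\to\cO(\sX)$ be a homomorphism taking each $U_{p,r}^\circ$ to a unit. Suppose that for a Zariski-dense set of $x\in\sX$, the weight and eigensystem at $x$ are those of a point of $\sE$. Then there is a map $\sX\to\sE$ over $\sW$ that induces $\psi$. This applies whenever a Zariski-dense set of $x$ correspond to $p$-refined RACARs of regular weight and level $K$.
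\end{proposition}

\begin{proof}
Map $\sX$ to $\sW\times\mathbf G_m$ using $\psi(\prod_rU_{p,r}^\circ)$. The fibre product of $\sX$ and $\sE$ over this base is finite over $\sX$, and its ring of functions is generated by $\cH$ over $\cO(\sX)$. So the subspace cut out by the equations $T=\psi(T)$, for $T\in\cH$, maps to $\sX$ by a closed immersion. Its image is Zariski-dense and $\sX$ is reduced, so this map is an isomorphism. The last sentence follows from Theorem \ref{thm:A}.
\end{proof}

\section{The dimension of symplectic families}

Let $N=2n$, and let $\tilde\pi$ be an optimally $P$-spin refinement of regular weight $\lambda$ and level $K$, as in \S\ref{sec:intro families}. Write $\eta=\eta_0|\cdot|^\sw$, with $\eta_0$ of finite order. As in the proofs in \cite{BGW}, we fix $\eta_0$. Thus in this section a RACAR of purity weight $\sw'$ is called symplectic if it has a Shalika model for $\eta_0|\cdot|^{\sw'}$. The \emph{symplectic locus} $\sS\subset\sE$ is the Zariski closure of the corresponding classical points.

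Let $\sW_0\subset\sW$ be the pure weight space. Let $\sW_{0,\lambda}^P\subset\sW_0$ consist of the weights that differ from $\lambda$ by a character of $L_P$. It has dimension $\#X_P+1$, and on it $\lambda_i-\lambda_j$ is constant whenever $i$ and $j$ are in the same block of $L_P$.

\subsection{Recap of the upper bound and of evaluation maps}

We use two known results. The first is proved in \cite[\S5]{BGW}.

\begin{theorem}\label{thm:upper}
Let $\sC$ be an irreducible component of $\sS$ through $\tilde\pi$. Then $w(\sC)\subset\sW_{0,\lambda}^P$, so $\dim\sC\leq\#X_P+1$. Moreover, $\sC$ contains a Zariski-dense set of symplectic points that are unramified at $p$, have distinct Satake parameters, and are optimally $P$-spin.
\end{theorem}

By permuting the Satake parameters within the blocks of $L_P$, we obtain from $\tilde\pi$ a refinement $\tilde\pi'$ that is \emph{$B$-spin}, meaning that $\theta_i$ is paired with $\theta_{2n+1-i}$ for all $i$.

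\begin{theorem}\label{thm:ev}
For any sufficiently small affinoid neighbourhood $\Omega$ of $\lambda$ in $\sW_0$, there is an $\cO(\Omega)$-linear map $\Ev:\hc{t}(S_K,\sD_\Omega)\to\cO(\Omega)$ with the following properties.
\begin{enumerate}[(i)]
\item If $\lambda'\in\Omega$ is algebraic and $\lambda'-\lambda$ is dominant, then the specialisation of $\Ev$ at $\lambda'$ factors through a functional $\Ev_{\lambda'}$ on $\hc{t}(S_K,V_{\lambda'}^\vee)$.
\item If $\Ev_{\lambda'}$ is non-zero on the cohomology of a RACAR, then that RACAR is symplectic.
\item $\Ev_\lambda$ is non-zero on the $\tilde\pi'$-eigenspace.
\end{enumerate}
\end{theorem}

\begin{proof}
This is the Friedberg--Jacquet evaluation map of \cite{BDGJW}, in the form given in \cite[\S10.1]{BGW}, for the Borel subgroup. Part (i) is its interpolation property, and (ii) is \cite[Prop.\ 4.15]{BDGJW}. For (iii), by \cite[Thm.\ 4.16]{BDGJW} its value on a suitable eigenvector is a non-zero multiple of a critical $L$-value times a zeta integral at $p$. As $\lambda$ is regular, we can choose a non-zero critical value \cite[Lem.\ 7.4]{BDW}. The zeta integral is non-zero as $\tilde\pi'$ is $B$-spin \cite[\S9]{BGW}. None of this involves the slope.

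These references work at a tame level fixing a particular test vector in $\pi_f^p$. As $\pi_f^p$ is irreducible, some prime-to-$p$ Hecke operator takes a $K^p$-invariant vector to this test vector. Composing with this operator gives the map at level $K$.
\end{proof}

\subsection{Cuspidality in families}

Say a point of $\sE$ is \emph{cohomological} if it has dominant algebraic weight $\lambda'$ and its eigensystem occurs in $\hc{\bullet}(S_K,V_{\lambda'}^\vee)$. Such a point has parameters $\theta_i$, defined by \eqref{eq:u}. By \cite{Fra98,HLTT16} it has a semisimple Galois representation, which is reducible if the point is not cuspidal.

Let $\sX\to\sE$ be a map from a reduced space, lying over $\sW_{0,\lambda}^P$, such that the cohomological points are Zariski-dense in $\sX$. The Galois representations interpolate to a pseudocharacter on $\sX$, by \cite[Prop.\ 7.1.1]{Che04} and \cite[Lem.\ 7.2.11]{BC09}. Let $K_P$ be the $P$-parahoric level with tame part $K^p$, and let $\sD^P$ denote the parahoric distributions of \cite{BW21}. We call $y\in\sX$ \emph{good} if at least one of the following holds:
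\begin{enumerate}[(a)]
\item the pseudocharacter is irreducible at $y$;
\item the $P$-parahoric eigensystem underlying $y$ does not occur in the boundary cohomology $\h_\partial^\bullet(S_{K_P},\sD_{w(y)}^P)$.
\end{enumerate}
A cuspidal point of non-$P$-critical slope satisfies (b) \cite[Lem.\ 5.14]{BW21}. So under the hypotheses of Theorem \ref{thm:B}, $\tilde\pi$ is good. Both conditions are the same for $\tilde\pi$ and $\tilde\pi'$.

\begin{lemma}\label{lem:good}
\begin{enumerate}[(i)]
\item The good points form a Zariski-open subset of $\sX$.
\item Let $y$ be a good cohomological point of regular weight and non-$P$-critical slope, with $\theta_i/\theta_j\neq p$ for all $i,j$. Then $y$ is cuspidal, and its component at $p$ is an irreducible unramified principal series.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Reducibility of a pseudocharacter is a closed condition. The failure of (b) is also closed, as it is the condition of lying in the support of the coherent sheaf of finite slope boundary cohomology (cf.\ \cite[Prop.\ 5.15]{BW21}).

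(ii) The principal series with parameters $\theta_i$ is irreducible. So it is the only irreducible representation whose Iwahori invariants contain the eigensystem of $y$ at $p$. Suppose $y$ is not cuspidal. Then (a) fails. In regular weight interior cohomology is cuspidal, so $y$ occurs in the classical boundary cohomology at level $K$. The principal series is then a subquotient of the boundary cohomology at infinite level at $p$, localised at the tame eigensystem of $y$. So the $P$-parahoric eigensystem underlying $y$ occurs in the classical boundary cohomology at level $K_P$. By the parahoric control theorem, with and without compact support \cite[\S4]{BW21}, (b) fails too. This is a contradiction.
\end{proof}

\subsection{Existence of $P$-spin families}

\begin{proposition}\label{prop:lower}
If $\tilde\pi$ is good, then $\sS$ has dimension at least $\#X_P+1$ at $\tilde\pi$.
\end{proposition}

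\begin{proof}
\textbf{Step 1: A family through $\tilde\pi'$.} Take $h\gg0$, and take $\Omega$ as in Theorem \ref{thm:ev}, small enough that slope $\leq h$ decompositions exist. By Theorem \ref{thm:A}, $\hc{t}(S_K,\sD_\Omega)^{\leq h}$ surjects onto $\hc{t}(S_K,V_\lambda^\vee)_\pi$. After shrinking $\Omega$, the Hecke algebra of the source has a direct factor $\mathbf T$, finite over $\cO(\Omega)$, whose only point above $\lambda$ is $\tilde\pi'$. By Theorem \ref{thm:ev}(iii), the corresponding summand contains a class $\Phi$ such that $\Ev(\Phi)$ is non-zero at $\lambda$. Shrinking again, we may assume $\Ev(\Phi)$ is a unit.

Let $\Omega_P$ be the connected component of $\Omega\cap\sW_{0,\lambda}^P$ through $\lambda$. Let $Z$ be the set of algebraic $\lambda'\in\Omega_P$ such that $\lambda'-\lambda$ is dominant and $\lambda'_r-\lambda'_{r+1}>C$ at every break $r$ of $L_P$. It is Zariski-dense for any constant $C$, and consists of regular weights. The functions $u_i$ of \eqref{eq:u} are units in $\mathbf T$, so their valuations are bounded. We take $C$ so large that every point of $\mathrm{Sp}(\mathbf T)$ above $Z$ has non-$P$-critical slope, and satisfies $|v_p(\theta_i/\theta_j)|>1$ for $i,j$ in different blocks.

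For $\lambda'\in Z$, the functional $\Ev_{\lambda'}$ is non-zero on the specialisation of $\Phi$, hence on one of its generalised eigencomponents. This gives a cohomological point $y_{\lambda'}\in\mathrm{Sp}(\mathbf T)$ above $\lambda'$. The Zariski closure of these points is finite over $\Omega_P$ with dense image. So it has an irreducible component $\sX$ that surjects onto $\Omega_P$, and we give $\sX$ its reduced structure. Then $\sX$ has dimension $\#X_P+1$, it contains $\tilde\pi'$, and the $y_{\lambda'}$ that lie in it are Zariski-dense in it. Like any reduced subspace of $\mathrm{Sp}(\mathbf T)$, it is a subspace of $\sE$.

\medskip
\textbf{Step 2: The family is symplectic.} For $i,j$ in the same block, $\theta_i/\theta_j$ is a constant multiple of $u_i/u_j$, so is analytic on $\sX$. It does not take the value $p$ at $\tilde\pi'$, as $\pi_p$ is unramified and generic. Also $\tilde\pi'$ is good. So Lemma \ref{lem:good}(ii) applies to all the $y_{\lambda'}\in\sX$ outside a proper closed subspace. These points are cuspidal, and they are symplectic by Theorem \ref{thm:ev}(ii). For each of them, every ordering of the Satake parameters at $p$ is a refinement.

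\medskip
\textbf{Step 3: Switching refinements.} Let $\sigma$ be the block-preserving permutation such that $\tilde\pi$ is obtained from $\tilde\pi'$ by replacing $\theta_i$ with $\theta_{\sigma(i)}$. Define $\psi:\cH\to\cO(\sX)$ to be the given map away from $p$, and put
\[
\psi(U_{p,r}^\circ)=\prod_{i\leq r}p^{\lambda_i-\lambda_{\sigma(i)}+\sigma(i)-i}\,u_{\sigma(i)}.
\]
The exponents are unchanged if we replace $\lambda$ with any $\lambda'\in Z$. So by \eqref{eq:u}, at each of the points of Step 2, $\psi$ gives another refinement of the same symplectic RACAR. Proposition \ref{prop:interp} yields a map $\sX\to\sE$ over $\sW$, taking $\tilde\pi'$ to $\tilde\pi$. Its image lies in $\sS$. It has finite fibres, as $\sX$ is finite over $\Omega_P$. The result follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm:B}}

By Theorem \ref{thm:A}, $\tilde\pi$ is a point of $\sS$. Let $\sC$ be an irreducible component of $\sS$ through it. By Theorem \ref{thm:upper}, $\dim\sC\leq\#X_P+1$. Consider the following Zariski-open conditions on $y\in\sC$:
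\begin{itemize}
\item[--] $y$ is good;
\item[--] no two adjacent coordinates of $w(y)$ are equal;
\item[--] $y$ lies on no other component of $\sS$.
\end{itemize}
The first two hold at $\tilde\pi$, so together the three define a non-empty open subset of $\sC$. It contains a point $y$ of the dense set in Theorem \ref{thm:upper}. Then $y$ is a good, optimally $P$-spin refinement of a symplectic RACAR of regular weight. Applying Proposition \ref{prop:lower} to $y$ gives $\dim\sC=\dim_y\sS\geq\#X_P+1$. \qed

\section{An explicit example for $\GL_4$}

We prove Theorem \ref{thm:C}. We use a tensor product family of the kind constructed by Hansen \cite[Thm.\ 1.3.2]{Han17}, and observe that such a family can pass through a symplectic point.

Let $p=11$. Let $f=\Delta$, of weight $k=12$ and level $1$. It is ordinary at $p$; let $\alpha,\alpha'$ be the roots of its Hecke polynomial, with $\alpha$ the unit root. Let $g=q\prod_{m\geq1}(1-q^{4m})^6$, of weight $l=3$, level $16$ and character $\chi_{-4}$. It has CM by $\Q(i)$, in which $p$ is inert. The roots of its Hecke polynomial at $p$ are $\beta=11$ and $\beta'=-11$.

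By \cite{Ram00}, the tensor product $f\boxtimes g$ is cuspidal. Let $\pi$ be its twist with Satake parameters
\begin{equation}\label{eq:example}
(\theta_1,\theta_2,\theta_3,\theta_4)=p^{-3/2}(\alpha\beta,\ \alpha\beta',\ \alpha'\beta,\ \alpha'\beta')
\end{equation}
at $p$. These are distinct, and we let $\tilde\pi$ be the refinement given by this ordering. The weight of $\pi$ is
\[
\lambda=(0,\ 2-l,\ 3-k,\ 5-k-l)=(0,-1,-9,-10),
\]
which is regular. On Galois representations,
\begin{equation}\label{eq:wedge}
\wedge^2(\rho_f\otimes\rho_g)=(\Sym^2\rho_f\otimes\det\rho_g)\oplus(\det\rho_f\otimes\Sym^2\rho_g).
\end{equation}
As $g$ has CM, this contains the character $\chi_{-4}\det\rho_f\det\rho_g$, and it contains no other character. The corresponding twisted exterior square $L$-function has a pole at $s=1$, so $\pi$ is symplectic. The character takes the value $\alpha\alpha'\beta^2$ at $p$. So $\theta_1$ is paired with $\theta_3$, and $\theta_2$ with $\theta_4$. Thus $X_P=\{2\}$, and $\#X_P+1=2$.

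Now let $\sX$ be the product of three small discs. The first parametrises the Hida family through $(f,\alpha)$. The second parametrises the Coleman family through $(g,\beta)$, which has constant slope $1$. The third parametrises twists by powers of $|\det|$. Consider the integer points of $\sX$ at which the weights $k'$ and $l'$ of the two families satisfy $l'>4$ and $k'\geq l'+2$. They are Zariski-dense.

At such a point we have newforms $f'$ and $g'$ of levels $1$ and $16$. Neither has CM. For $f'$ this is because it has level $1$. For $g'$ it is because a CM form of weight $l'$ and level prime to $p$ has slopes in $\{0,(l'-1)/2,l'-1\}$. As their weights differ, $f'\boxtimes g'$ is cuspidal \cite{Ram00}. It has regular weight and bounded conductor, so we may choose one level $K$ for all these points. With the ordering \eqref{eq:example}, formula \eqref{eq:u} gives
\[
(u_1,u_2,u_3,u_4)=\big(\alpha\beta,\ -\alpha/\beta,\ \beta/\alpha,\ -1/(\alpha\beta)\big),
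\]
where $\alpha$ and $\beta$ now denote the $U_p$-eigenvalues of the two families. These are analytic units on $\sX$, and the unramified Hecke eigenvalues are also analytic.

Proposition \ref{prop:interp} gives a map $\sX\to\sE$ through $\tilde\pi$. Its composite with $w$ identifies $\sX$ with a neighbourhood of $\lambda$ in the $3$-dimensional space $\sW_0$. Its image is therefore a $3$-dimensional classical cuspidal family through $\tilde\pi$, which proves Theorem \ref{thm:C}. \qed

\begin{remark}
By Theorem \ref{thm:upper}, this family is not symplectic. It is orthogonal, and is a transfer from $\GL_2\times\GL_2$, which has discrete series. So it is consistent with the philosophy of \cite[\S1.3]{BGW}. The orthogonal and symplectic loci are able to meet at $\tilde\pi$ because $\pi\cong\pi\otimes\chi_{-4}$. The example says nothing against the predictions of \cite[\S4.5]{BGW} for representations with no self-twist.
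\end{remark}

\end{document}
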